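\documentclass[12pt]{amsart}
\usepackage{fullpage,url,amssymb}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Isoc}{Isoc}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Fitt}{Fitt}
\newcommand{\fg}{\mathrm{fg}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BN}{\mathbb N}
\newcommand{\hD}{\widehat D}

\begin{document}
\title{Isocrystals on singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

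\begin{abstract}
The isogeny category of finitely presented crystals on a connected variety in characteristic $p$ is known to be Tannakian when the variety is regular. We prove that it is Tannakian for every local complete intersection, and that for all other varieties it is not even abelian. We also construct a crystalline fundamental group for varieties with arbitrary singularities.

The negative part rests on a theorem about $p$-torsion in divided power envelopes.
\end{abstract}

\keywords{Isocrystal, crystalline fundamental group, divided power envelope, local complete intersection}
\subjclass[2020]{Primary 14F30; Secondary 14F35, 14M10}

\maketitle

\section{Introduction}

In this paper $k$ is a perfect field of characteristic $p>0$, $W:=W(k)$, and $K:=W[1/p]$. The case $p=2$ is included. A \emph{variety} is a separated $k$-scheme of finite type; it need not be reduced. We write ``lci'' for ``local complete intersection''.

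\subsection{The problem}
Let $X$ be a connected variety. Let $\Isoc(X)$ be the category obtained from finitely presented crystals on the crystalline site of $X/W$ by inverting $p$ on morphisms. If $X$ is smooth then $\Isoc(X)$ is Tannakian; the argument goes back to Ogus \cite[Cor.~2.9]{O} and Berthelot \cite[\S 2.3.4]{B}. The dual group is the crystalline fundamental group, which is studied, e.g., in \cite{ES} and \cite{DTZ}. Drinfeld \cite[Cor.~3.3.3]{Dr} extended the Tannakian property to connected Noetherian $\mathbb F_p$-schemes that locally have a finite $p$-basis. All of these schemes are regular.

\emph{For which singular varieties is $\Isoc(X)$ Tannakian, or at least abelian?} To our knowledge, this has remained open. Convergent and overconvergent isocrystals form Tannakian categories on every connected variety. For $\Isoc(X)$, even work devoted to singular varieties, such as that of Langer--Zhang \cite{LZ}, assumes regularity. The difficulty is that crystals are modules over divided power (PD) envelopes. These rings are not Noetherian, and they may have $p$-torsion.

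\subsection{The answer}
Theorem~\ref{t:main} answers the question:
\[
\Isoc(X)\text{ is Tannakian}\iff \Isoc(X)\text{ is abelian}\iff X\text{ is lci}.
\]
The same holds for the category $\Isoc_{\fg}(X)$ defined by finitely generated crystals.

\subsection{Arbitrary singularities}
Theorem~\ref{t:general} says that a crystalline fundamental group exists nevertheless. For any connected $X$, invert the morphisms of $\Isoc_{\fg}(X)$ that are isomorphisms at one closed point. The resulting category $\Isoc^\circ(X)$ is Tannakian and does not depend on the point. It is also a full subcategory of $\Isoc_{\fg}(X)$, and it equals $\Isoc(X)$ if $X$ is lci.

\begin{rem}
In contrast with the convergent theory, this category sees nilpotents. Let $X=\Spec k[x]/(x^2)$ and $m>2(p-1)$. Let $N$ be the companion matrix of the polynomial $t^m-p$. The connection $d+N\,dx$ defines a crystal on $X$. Its fundamental solution $\exp(-Nx)$ does not converge on the disk $|x|^{2(p-1)}\le |p|$, so by \S\ref{sss:tube} the isocrystal is not constant.
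\end{rem}

\subsection{Torsion in PD envelopes}
Berthelot and Ogus found $p$-torsion in the PD envelope of $k[x,y]/(x,y)^2$, see \cite[Appendix]{BO83}. Torsion in the crystalline cohomology of singular varieties was studied further by Bhatt \cite{Bh}. Torsion of bounded exponent disappears up to isogeny, so we need more. Theorem~\ref{t:torsion} shows that the PD envelope of \emph{every} non-lci singularity has torsion of unbounded exponent, which survives $p$-adic completion. This is the main technical result.

Three known techniques are used in the positive direction. Local projectivity is proved with Fitting ideals, as in \cite[\S 3.4]{Dr}. Lattices are obtained from a descent theorem of Drinfeld \cite[Prop.~3.6.5]{Dr}, whose method goes back to \cite{O}. Connected components of tubes are computed by tilting, as in Hattori's work \cite{H}.

\section{Crystals on a variety}

\subsection{PD envelopes}

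\subsubsection{Generators and relations}\label{sss:PD}
Let $P$ be a $p$-torsion-free $\BZ_{(p)}$-algebra and let $J=(p,f_1,\dots,f_r)$ be an ideal. Let $D$ be the PD envelope of $J$, compatible with the divided powers on $pP$. Let $\hD$ be its $p$-adic completion. We write $\gamma_n$ for divided powers, $\gamma_\nu(f):=\prod\gamma_{\nu_i}(f_i)$ for $\nu\in\BN^r$, and $P\langle u\rangle$ for the PD polynomial algebra in $u_1,\dots,u_r$.

By \cite[Section 07H7]{St}, $D$ is the quotient of $P\langle u\rangle$ by the ideal generated by
\begin{equation}\label{e:presentation}
u_i-f_i\qquad\text{and}\qquad \gamma_n\Big(\sum\alpha_iu_i-pb\Big),
\end{equation}
where $n\ge1$ and $\sum\alpha_if_i=pb$ runs through all relations of this form in $P$. In particular, $D[1/p]=P[1/p]$. The formation of $D$ commutes with flat extensions of $P$, see \cite[Prop.~3.21]{BO78}. ``Torsion'' will mean $p$-power torsion.

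\subsubsection{Charts}\label{sss:charts}
A \emph{chart} of $X$ is a nonempty connected affine open $U\subset X$ with a presentation $U=\Spec P/J$, where $P$ is a polynomial ring over $W$ in finitely many variables $x_j$. Cover $X$ by finitely many charts $(U_i,P_i)$.

Since $X$ is separated, $U_{i_0}\cap\dots\cap U_{i_n}$ is closed in the spectrum of $P_{i_0}\otimes_W\dots\otimes_W P_{i_n}$. Let $D_{i_0\dots i_n}$ be the corresponding PD envelope, and let $D^n$ be the product of these rings over all $(i_0,\dots,i_n)$. We obtain a cosimplicial ring $D^\bullet$.

\begin{lem}\label{l:flat}
The coface maps of $D^\bullet$ are flat.
\end{lem}

\begin{proof}
We treat $D_i\to D_{ij}$; the general case differs only in notation. We can localize on $\Spec P_i\otimes P_j$. Away from $U_i\cap U_j$ we are taking the envelope of the unit ideal, which amounts to inverting $p$. Flatness there follows from $D_i[1/p]=P_i[1/p]$.

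Near a point of $U_i\cap U_j$, invert an element $h\in P_i$ that defines an open subset of $U_i$ contained in $U_j$. The ideal of $U_i\cap U_j$ is then generated by that of $U_i$ and elements $x-\varphi_x$. Here $x$ runs through the variables of $P_j$, and $\varphi_x\in P_i[1/h]$. So $D_{ij}[1/h]$ is a PD polynomial algebra over $D_i[1/h]$.
\end{proof}

\subsection{Notation and terminology for crystals}

\subsubsection{Crystals as modules}\label{sss:modules}
All crystals are assumed quasi-coherent. The formal scheme $\Spf\hD^0$ covers the final object of the crystalline topos, and its \v Cech nerve is $\Spf\hD^\bullet$. Thus $\Spf\hD^\bullet$ is the nerve of a flat groupoid. A crystal is a $p$-adically separated and complete $\hD^0$-module $M$ with a descent datum for this groupoid, tensor products being completed.

On a single chart, a descent datum is the same as an integrable connection such that the iterated derivatives of each element tend to zero, see \cite[Thm.~6.6]{BO78}. The structure crystal is denoted by $\cO$.

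A crystal is \emph{finitely generated} if $M$ is. It is \emph{finitely presented} if each $M/p^nM$ is finitely presented over $D^0/p^nD^0$. Inverting $p$ on morphisms gives the tensor categories
\[
\Isoc(X)\subset\Isoc_{\fg}(X).
\]
The cokernel of a map of crystals is the quotient by the closure of the image. It is still a cokernel in the isogeny category.

\subsubsection{Fibers}
Let $x\in X$ be a closed point and $K_x:=W(k(x))[1/p]$. Evaluating on $W(k(x))$ and inverting $p$ gives a tensor functor $\omega_x$ from $\Isoc_{\fg}(X)$ to $K_x$-vector spaces. It is computed by base change along any lift $\hD^0\to W(k(x))$ of $x$.

\subsubsection{Ideals}
An \emph{ideal of $\cO$} is a closed ideal $\fa\subset\hD^0$ such that the descent datum passes to $\hD^0/\fa$. Ideals correspond to quotient crystals of $\cO$, so the notion does not depend on the charts. The closure of any sum of ideals is an ideal. We say that $\fa$ \emph{vanishes at $x$} if $\omega_x(\cO/\fa)\ne0$.

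\subsubsection{Subcrystals}
Let $E$ be a crystal killed by $p^n$. A \emph{subcrystal} of $E$ is a submodule compatible with the descent datum. By Lemma~\ref{l:flat}, this notion is independent of the charts and local on $X$.

\begin{lem}\label{l:union}
A crystal $E$ killed by $p^n$ is the filtered union of its finitely generated subcrystals.
\end{lem}

\begin{proof}
On a chart, subcrystals are submodules stable under the connection. An element has only finitely many nonzero iterated derivatives, so the lemma holds there.

It remains to extend a finitely generated subcrystal $G\subset E|_V$ from an open set $V$ to $V\cup U_i$. The scheme $\Spec D_i/p^nD_i$ has the same underlying space as $U_i$. The sections of $E$ on it whose restrictions to $V\cap U_i$ lie in $G$ form a quasi-coherent subsheaf. This subsheaf is stable under the connection and extends $G|_{V\cap U_i}$. Since $V\cap U_i$ is quasi-compact, one of its finitely generated subcrystals already extends $G|_{V\cap U_i}$. Glue that subcrystal to $G$.
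\end{proof}

\subsection{The theorems}
From now on $X$ is a nonempty connected variety and $x\in X$ is a closed point.

\begin{thm}\label{t:main}
Let $\mathcal I$ be either $\Isoc(X)$ or $\Isoc_{\fg}(X)$. The following are equivalent:

(i) $X$ is lci;

(ii) $\mathcal I$ is Tannakian;

(iii) $\mathcal I$ is abelian;

(iv) every object of $\mathcal I$ is dualizable;

(v) the functor $\omega_x$ on $\mathcal I$ reflects isomorphisms.
\end{thm}

\begin{thm}\label{t:general}
(i) An ideal of $\cO$ either vanishes at all closed points or contains a power of $p$. There is a largest ideal $\fn$ of the first kind.

(ii) Let $\Isoc^\circ(X)$ be the isogeny category of finitely generated crystals killed by $\fn$, with unit object $\cO/\fn$. It is Tannakian over a field between $K$ and $K_x$, and $\omega_x$ is a fiber functor.

(iii) The functor $E\mapsto E\otimes(\cO/\fn)$ identifies $\Isoc^\circ(X)$ with the localization of $\Isoc_{\fg}(X)$ at the morphisms inverted by $\omega_x$.

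(iv) If $X$ is lci then $\fn=0$, and the inclusion $\Isoc(X)\to\Isoc_{\fg}(X)=\Isoc^\circ(X)$ is an equivalence.
\end{thm}

Theorem~\ref{t:general} is proved in \S\ref{s:tannakian}. It shows that condition (i) of Theorem~\ref{t:main} implies the others. The converse implications are proved in \S\ref{s:converse}, using \S\ref{s:torsion}.

\begin{rem}
The ideal $\fn$ contains the closure of the torsion of $\hD^0$ (Lemma~\ref{l:torsion-free}). We do not know whether they are equal, and we will not need this.
\end{rem}

\section{The Tannakian category}\label{s:tannakian}

\subsection{The tube of a chart}

\subsubsection{Definition}\label{sss:tube}
Let $U=\Spec P/J$ be a chart, with $J=(p,f_1,\dots,f_r)$. Put $\rho:=|p|^{1/(p-1)}$. Let $T$ be the affinoid subdomain of the closed unit polydisk over $K$ defined by $|f_i|\le\rho$. We view $T$ as a Berkovich space. The elements $\gamma_\nu(f)$ are bounded by $1$ on $T$. So we have a homomorphism $\hD\to\cO(T)$, which commutes with the derivations $\partial/\partial x_j$.

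\begin{lem}\label{l:spectrum}
(i) Let $L$ be a complete valued extension of $K$. Every $W$-algebra homomorphism $\hD\to\cO_L$ comes from an $L$-point of $T$.

(ii) If an ideal $I\subset\hD$ generates the unit ideal of $\cO(T)$, then it contains a power of $p$.
\end{lem}

\begin{proof}
(i) The images of the $f_i$ satisfy $|f_i|^n\le|n!|$ for all $n$, so $|f_i|\le\rho$. This gives a point of $T$. It induces the given homomorphism because $P[1/p]$ is dense in $\hD[1/p]$.

(ii) Let $\mathcal D$ be the separated completion of $\hD[1/p]$, which is a Banach algebra. By (i), the quotient of $\mathcal D$ by the closure of $I\mathcal D$ has empty spectrum. So it is zero by \cite[Thm.~1.2.1]{Be}. Hence $I[1/p]$ is dense in $\hD[1/p]$. It therefore meets the image of $1+p\hD$, which consists of units.
\end{proof}

\begin{lem}\label{l:connected}
$T$ is nonempty and connected.
\end{lem}

\begin{proof}
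Let $\bar J\subset k[x]=P/pP$ be the image of $J$. Let $S$ be the compact space of multiplicative seminorms $\alpha$ on $k[x]$ that are bounded by $1$ everywhere and by $\rho$ on $\bar J$.

For $\mathfrak p\in U$, let $\alpha_{\mathfrak p}\in S$ be the trivial seminorm with kernel $\mathfrak p$. The path $\alpha^\lambda$, $1\le\lambda\le\infty$, joins any $\alpha\in S$ to some $\alpha_{\mathfrak p}$. If $\mathfrak p\subset\mathfrak p'$ are points of $U$, choose a real valuation $\alpha$ of the residue field of $\mathfrak p$ with center $\mathfrak p'$. Then $\alpha^\lambda$, $0\le\lambda\le\infty$, joins $\alpha_{\mathfrak p}$ to $\alpha_{\mathfrak p'}$. Since $U$ is connected, so is $S$.

Give $k((t))$ the norm with $|t|=|p|$. Let $T^\flat$ be the subset $|\bar f_i|\le\rho$ of the closed unit polydisk over $k((t))$. It maps to $S$. The fiber over $\alpha$ is the circle $|t|=|p|$ in the Berkovich line over the completed residue field of $\alpha$. These circles are nonempty and connected, so the compact space $T^\flat$ is nonempty and connected.

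Adjoining all $p$-power roots of $t$ and the $x_j$ does not change the space $T^\flat$. Tilting \cite[Thm.~6.3]{Sch} identifies the resulting polydisk with the one obtained in characteristic $0$ by adjoining compatible $p$-power roots of $p$ and the $x_j$. It matches $|\bar f_i|$ with $|\bar f_i^{\,\sharp}|$. We have $\bar f_i^{\,\sharp}\equiv f_i\bmod p$ and $|p|\le\rho$. So $T^\flat$ is identified with the preimage of $T$, which surjects onto $T$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:general}(i)}\label{ss:dichotomy}
Let $\fa$ be an ideal of $\cO$. On a chart it generates an ideal of $\cO(T)$ stable under all $\partial/\partial x_j$. The ring $\cO(T)$ is regular, so it is a domain by Lemma~\ref{l:connected}. If our ideal has a zero, then its elements have zero Taylor series there, and it is the zero ideal. By Lemma~\ref{l:spectrum}(ii), on each chart $\fa$ either maps to zero in $\cO(T)$ or contains a power of $p$.

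In the first case $\fa$ vanishes at all closed points of the chart, by Lemma~\ref{l:spectrum}(i). In the second case it vanishes at none. Since $X$ is connected, the same case occurs on all charts. Finally, let $\fn$ be the closure of the sum of all ideals that vanish at $x$. \qed

\subsection{Proof of Theorem~\ref{t:general}(ii,iii)}
Let $R^n$ be the value of $\cO/\fn$ on $\hD^n$. Then $\Spf R^\bullet$ is the nerve of a flat groupoid.

\begin{lem}\label{l:torsion-free}
The rings $R^n$ are torsion-free.
\end{lem}

\begin{proof}
For a complete module $M$, let $M_{\mathrm{tf}}$ be its quotient by the closure of its torsion. This is the completion of a torsion-free module, so it is torsion-free.

A complete module is torsion-free if and only if it is flat over $\BZ/p^n\BZ$ modulo each $p^n$. So completed flat base change preserves torsion-freeness. It follows that it commutes with $M\mapsto M_{\mathrm{tf}}$. Thus $(R^\bullet)_{\mathrm{tf}}$ is a quotient crystal of $\cO/\fn$ with nonzero fiber at $x$. By maximality of $\fn$, it equals $\cO/\fn$.
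\end{proof}

\begin{lem}\label{l:projective}
Let $M$ be a finitely generated $R^0$-module whose completion underlies a crystal.

(i) $M[1/p]$ is a projective $R^0[1/p]$-module of constant rank.

(ii) There are $R^0$-linear maps $M\to(R^0)^n\to M$ whose composition is a power of $p$.
\end{lem}

\begin{proof}
(i) Fitting ideals commute with base change. So the closure of $\Fitt_j(M)$ in $R^0$ is the image of an ideal of $\cO$ containing $\fn$. By Theorem~\ref{t:general}(i), this closure is zero or contains some $p^c$. In the latter case $\Fitt_j(M)$ meets $p^c(1+pR^0)$, so it contains $p^c$.

For the least $j$ with $\Fitt_j(M)\ne0$, we get $\Fitt_{j-1}(M[1/p])=0$ and $\Fitt_j(M[1/p])=(1)$. This means that $M[1/p]$ is locally free of rank $j$.

(ii) Split a surjection $(R^0)^n\to M$ after inverting $p$, and clear denominators on a finite set of generators.
\end{proof}

Let $\Vect$ be the category of finitely generated projective $R^0[1/p]$-modules with a descent datum over $R^\bullet[1/p]$. By Lemma~\ref{l:projective}, inverting $p$ defines a tensor functor
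\begin{equation}\label{e:Vect}
\Isoc^\circ(X)\to\Vect .
\end{equation}
Here part (ii) of the lemma ensures that completed and ordinary base change agree after inverting $p$.

\begin{prop}\label{p:Vect}
The functor \eqref{e:Vect} is an equivalence. Every object of $\Vect$ comes from a finitely generated torsion-free crystal.
\end{prop}

\begin{proof}
The modules in question are finitely generated and have bounded torsion, also after base change to $R^1$. This gives full faithfulness.

For essential surjectivity we use \cite[Prop.~3.6.5]{Dr}. It applies to a flat groupoid of $\BZ_p$-flat, quasi-compact and quasi-separated $p$-adic formal schemes. It states that a $\BZ_p$-flat quasi-coherent module with a descent datum in the isogeny category is isogenous, compatibly with that datum, to a $\BZ_p$-flat module with an integral descent datum.

An object of $\Vect$ is the image of an idempotent on $R^0[1/p]^n$. The image $M$ of $(R^0)^n$ under this idempotent is a complete torsion-free lattice in it. The cited result gives a lattice $M'$ that is a crystal. After scaling, we can assume $p^cM'\subset M\subset M'$.

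By Lemma~\ref{l:union}, the image of $M$ in $M'/p^cM'$ lies in a finitely generated subcrystal. Its preimage $M''\subset M'$ is a crystal by flatness. It is generated by $M$ and finitely many further elements, so it is finitely generated.
\end{proof}

\subsubsection{End of the proof}
The category $\Vect$ has duals. Up to a power of $p$, a morphism in it comes from a map of finitely generated crystals $\varphi:M\to M'$. By Lemma~\ref{l:projective}(i) applied to $M'/\varphi(M)$, the cokernel of $\varphi[1/p]$ is projective of constant rank. So its kernel and image are direct summands. They commute with base change and inherit descent data.

Thus $\Vect$ is abelian, and $\omega_x$ is exact. Since ranks are constant, $\omega_x$ is faithful. A nonzero endomorphism of the unit has cokernel of rank zero and is therefore invertible. So these endomorphisms form a field, which contains $K$ and embeds into $K_x$. This proves (ii).

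The functor $E\mapsto E\otimes(\cO/\fn)$ is left adjoint to the full embedding $\Isoc^\circ(X)\to\Isoc_{\fg}(X)$. It is therefore the localization at the morphisms that it inverts. It does not change $\omega_x$, and $\omega_x$ reflects isomorphisms on $\Isoc^\circ(X)$. This proves (iii). \qed

\subsection{Proof of Theorem~\ref{t:general}(iv)}
If $X$ is lci, we can choose charts on which $A=k[x]/(\bar f_1,\dots,\bar f_r)$ has pure codimension $r$.

\begin{lem}\label{l:lci}
On such a chart, the map $\hD\to\cO(T)$ is injective, and the rings $D/p^nD$ are coherent.
\end{lem}

\begin{proof}
Let the elements $e_\lambda\in P$ lift a $k$-basis of $A$. The ring $D/pD$ is a quotient of
\[
C:=k[x]\otimes_{k[u]}k\langle u\rangle,\qquad u_i\mapsto\bar f_i ,
\]
and $C$ is spanned by the $e_\lambda\gamma_\nu(u)$. So each element of $\hD$ is a sum $\sum c_{\lambda\nu}e_\lambda\gamma_\nu(f)$, with $c_{\lambda\nu}\in W$ tending to zero.

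Let $\varpi^{p-1}=p$. Then $\cO(T)\otimes_KK(\varpi)$ is obtained by inverting $p$ in the completion of $W[\varpi][x,z]/(f_i-\varpi z_i)$. This completion is flat over $W[\varpi]$ by the complete intersection assumption, and its reduction is $A[z]$. So the $e_\lambda z^\nu$ form an orthonormal basis. The element $e_\lambda\gamma_\nu(f)$ maps to a nonzero multiple of $e_\lambda z^\nu$. This proves injectivity and shows that the coefficients $c_{\lambda\nu}$ are unique.

In particular, $\hD$ is torsion-free and $D/pD=C$. The ring $C$ is obtained from $k[x]/(\bar f_i^{\,p})$ by adjoining countably many variables with zero $p$-th powers. It is a filtered colimit of Noetherian rings along flat maps, so it is coherent. As a module over itself, $D/p^nD$ is a successive extension of copies of the coherent module $D/pD$. So it is coherent too.
\end{proof}

By \S\ref{ss:dichotomy} and the lemma, $\fn=0$. By Proposition~\ref{p:Vect}, it remains to show that a finitely generated torsion-free crystal $M$ is finitely presented.

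Choose $M\to(\hD^0)^n\to M$ with composition $p^c$. Let $\bar M$ be the image of $M$ in $(D^0/p^{N+c}D^0)^n$. The kernel of $M\to\bar M$ lies in $p^NM$, so $M/p^NM=\bar M/p^N\bar M$. The module $\bar M$ is finitely presented by coherence. \qed

\section{Torsion in PD envelopes}\label{s:torsion}

\subsection{The statement}

\begin{thm}\label{t:torsion}
Let $\Spec P/J$ be a chart that is not lci. Then there is a homomorphism $y:D\to\cO_L$, where $\cO_L$ is a complete discrete valuation ring of mixed characteristic $(0,p)$, with the following property. For every $m$ there exist an integer $N$ and an ideal $\fb\subset D$, generated by finitely many torsion elements, such that for $\theta\in D$,
\begin{equation}\label{e:torsion}
\theta\fb\subset p^ND\quad\Longrightarrow\quad y(\theta)\in p^m\cO_L .
\end{equation}
\end{thm}

Taking $\theta=p^{m-1}$, we see that the torsion of $\hD$ has unbounded exponent. By continuity, \eqref{e:torsion} also holds with $\hD$ in place of $D$.

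\subsubsection{Flat extensions}\label{sss:flat extension}
It suffices to prove the conclusion for the envelope of $JP'$, where $P\to P'$ is any flat ring homomorphism. Indeed, this envelope is $D\otimes_PP'$, and each of its torsion elements is a $P'$-linear combination of torsion elements of $D$.

\subsubsection{Strategy}
Torsion will be detected by deforming the divided powers of the $f_i$ while keeping the $f_i$ fixed (\S\ref{ss:detect}). If the chart fails to be lci at a generic point, we find torsion elements by counting (\S\ref{ss:generic}). Otherwise we write them down (\S\ref{ss:special}).

\subsection{Detecting torsion}\label{ss:detect}
Suppose that $P$ is Noetherian and local with maximal ideal $\fm\supset J$. Suppose that $f_1,\dots,f_r$ lift a minimal set of generators of $\bar J=J/pP$. Let $B$ be a torsion-free $P$-algebra containing all $f_i^n/n!$. Let $\mathfrak i\subset B\langle v_1,\dots,v_r\rangle$ be the ideal generated by the $v_i$ and by the sets $\fm^{|\nu|}\gamma_\nu(v)$ for $\nu\ne0$.

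\begin{lem}\label{l:detect}
There is a $P$-algebra homomorphism $D\to B\langle v\rangle/\mathfrak i$ such that
\[
\gamma_n(f_i)\mapsto\gamma_n(f_i+v_i)=\sum_j\gamma_{n-j}(f_i)\gamma_j(v_i).
\]
Its constant term is the homomorphism $D\to B$ induced by $D\to P[1/p]$.
\end{lem}

\begin{proof}
Map $P\langle u\rangle$ to $B\langle v\rangle$ by $u_i\mapsto f_i+v_i$. The elements \eqref{e:presentation} go to $v_i$ and to
\[
\gamma_n\Big(\sum\alpha_iv_i\Big)=\sum_{|\nu|=n}\alpha^\nu\gamma_\nu(v).
\]
By minimality of the generators, all $\alpha_i$ lie in $\fm$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:torsion}: the case of a non-lci generic point}\label{ss:generic}
Localize $P$ at such a point, and keep the notation of \S\ref{ss:detect}. Then $P$ is regular, and $J$ is $\fm$-primary. If $d:=\dim P/pP$, then $r>d$.

\subsubsection{The homomorphism}
Write $\fm=(p,t_1,\dots,t_d)$ and take for $B$ the discrete valuation ring $P/(t_1,\dots,t_d)$. Let $\cO_L$ be its completion. The ideal $(v_1,\dots,v_r)$ is spanned by the elements $\nu_i\gamma_\nu(v)$. It contains $p^{|\nu|}\gamma_\nu(v)$ for $\nu\ne0$, so it equals $\mathfrak i$. Lemma~\ref{l:detect} gives a homomorphism
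\[
D\to G:=B\oplus\bigoplus_{\nu\ne0}\big(B/\gcd(\nu)B\big)\,\gamma_\nu(v).
\]
Let $y$ be its constant term.

Let $F_n\subset D$ be the $P$-span of the $\gamma_\nu(f)$ with $|\nu|\le n$, and let $T_n$ be its torsion submodule. By triangularity, $F_n$ maps onto the part of $G$ of degree at most $n$.

\begin{lem}\label{l:generators}
The $P$-module $F_n/T_n$ can be generated by $O(n^d)$ elements.
\end{lem}

\begin{proof}
This module embeds into $P[1/p]$. Multiplication by $n!$ identifies it with an ideal $I\subset P$ that contains $p^n$ and all $f_i^n$. So $I\supset\fm^s$ with $s=O(n)$. Put $\bar P:=P/\fm^{s+1}$ and $\bar I:=I/\fm^{s+1}$.

The minimal number of generators of $I$ is at most the length of $\bar I/p\bar I$. On a module of finite length, the kernel and cokernel of $p$ have equal length. So the length of $\bar I/p\bar I$ is at most that of $\bar P/p\bar P$, which is $\binom{s+d}{d}$.
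\end{proof}

\subsubsection{End of the proof}
The image $H_n$ of $T_n$ lies in the sum $G_n^+$ of the components of $G$ with $0<|\nu|\le n$. The module $G_n^+/H_n$ is a quotient of $F_n/T_n$ and is killed by $p^{\lfloor\log_pn\rfloor}$. So its length is $O(n^d\log n)$.

Order $\BN^r$ lexicographically and filter $G_n^+$ by the lowest index that occurs. Then $H_n$ surjects onto all but $O(n^d\log n)$ of the graded pieces. For fixed $m$, the number of $\nu\in p^m\BN^r$ with $|\nu|\le n$ grows like $n^r$, and $r>d$. Hence there are a nonzero $\nu\in p^m\BN^r$ and a torsion element $\tau\in D$ with
\[
\tau\mapsto\gamma_\nu(v)+\text{terms of higher index}.
\]
The coefficient of $\gamma_\nu(v)$ in the image of $\theta\tau$ is $y(\theta)$ modulo $\gcd(\nu)$. So \eqref{e:torsion} holds for $\fb=(\tau)$ and $N=m$. \qed

\subsection{Proof of Theorem~\ref{t:torsion}: the generically lci case}\label{ss:special}
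Choose a non-lci closed point. By \S\ref{sss:flat extension}, we can make $k$ algebraically closed and complete at a point above it. Thus $P=W[[x_1,\dots,x_d]]$. Put $R:=P/pP$. Let $c$ be the height of $\bar J$ and $r$ its minimal number of generators. Then $r>c$.

\subsubsection{Choice of generators}
At a minimal prime of height $c$, the ideal $\bar J$ is a complete intersection. This prime is therefore not maximal. The punctured spectrum of $R$ is Jacobson, so there is a prime $\mathfrak r\supset\bar J$ with $\dim R/\mathfrak r=1$ at which $\bar J$ is a complete intersection of height $c$. Let $V=k[[s]]$ be the normalization of $R/\mathfrak r$, and let $z:P\to V$ be the natural map. The maximal free quotient $\Lambda$ of $\bar J\otimes_RV$ has rank $c$.

Since $k$ is infinite, we can choose minimal generators $\bar f_1,\dots,\bar f_r$ so that the first $c$ form a regular sequence and map to a basis of $\Lambda$. (Choose them successively in the $k$-span of any minimal generating set, avoiding finitely many proper subspaces.) They generate $\bar J_{\mathfrak r}$. So after lifting to $P$ we have relations
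\begin{equation}\label{e:relations}
af_j=\sum_{i\le c}a_{ji}f_i+pb_j\quad(c<j\le r),\qquad z(a)\ne0,\quad z(a_{ji})\in z(a)V .
\end{equation}

We can also arrange that, for some $C_0$,
\begin{equation}\label{e:nilpotent}
b_j^{C_0}\in(p,f_1,\dots,f_c)\quad\text{for all }j.
\end{equation}
Indeed, by \S\ref{sss:flat extension} we can pull back along a lift $P\to P$ of Frobenius. This replaces $J$ by $(p,f_1^p,\dots,f_r^p)$. Raising \eqref{e:relations} to the $p$-th power gives relations of the same form for $f_i^p$, $a^p$, $a_{ji}^p$. The new $b_j$ lie in $(p,f_1,\dots,f_c)$, hence in the radical of $(p,f_1^p,\dots,f_c^p)$. The new generators are minimal because Frobenius is flat.

From now on we assume \eqref{e:nilpotent}. In particular, $z(b_j)=0$. Let $\mu$ be the $s$-adic order of $z(a)$. By minimality, $\mu\ge1$.

\subsubsection{A transversal slice}
Extend $p,f_1,\dots,f_c$ to a system of parameters of $P$ by elements $t_1,\dots,t_{d-c}$. Then $P$ is free of some finite rank $l$ over $W[[t,u]]$, where $u=(u_1,\dots,u_c)$ and $u_i\mapsto f_i$. Map each $t_j$ to an element of $sW[[s]]$ lifting $z(t_j)$, and put
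\[
\cP:=P\otimes_{W[[t,u]]}W[[s,u]] .
\]
The algebra $\bar\cP:=\cP/(p,u)$ is free of rank $l$ over $V$, and $z$ induces a retraction $z:\bar\cP\to V$.

Consider the idempotent of $\bar\cP[1/s]$ that cuts out the local factor at $\ker z$. Multiply it by $s^C$, $C\ge1$, so that it lies in $\bar\cP$, and lift the result to $\varepsilon\in\cP$. Then
\begin{equation}\label{e:epsilon}
\varepsilon(\varepsilon-s^C)\in(p,u),\qquad \varepsilon h^l\in(p,u)\quad\text{for }h\in\cP\text{ with }z(h)=0 .
\end{equation}

Fix integers $m_1,m_2$ such that
\[
m_1>2lC+8l\mu,\qquad m_2\ge\max(pm_1,\,4\mu C_0),\qquad\mu\mid m_2 .
\]
Let $\pi^{m_2}=p$. Let $\cT$ be the affinoid algebra over $K(\pi)$ of the polydisk $|u_i|\le|\pi|^{m_1}$. Map $W[[s,u]]$ to $\cT$ by $s\mapsto\pi$, and let $Y$ be the affinoid space of $\cP\otimes_{W[[s,u]]}\cT$. On $Y$, elements of $\cP$ are bounded by $1$, and elements of $(p,u)$ are bounded by $|\pi|^{m_1}$.

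\begin{lem}\label{l:slice}
The subset $Y_1:=\{|\varepsilon|\ge|\pi|^C\}$ is a union of connected components of $Y$. It contains a point with $u=0$. On $Y_1$ we have
\[
|a|=|\pi|^\mu,\qquad|a_{ji}|\le|a|,\qquad|b_j|\le|a|^8 .
\]
\end{lem}

\begin{proof}
By the first relation in \eqref{e:epsilon}, the complement of $Y_1$ is the affinoid subdomain $|\varepsilon|\le|\pi|^{C+1}$. This proves the first assertion.

Modulo $(p,u)$, the characteristic polynomial of $\varepsilon$ is $Z^{l-l'}(Z-s^C)^{l'}$ for some $l'\ge1$. At $u=0$, $s=\pi$, the coefficient of $Z^{l-l'}$ therefore has absolute value $|\pi|^{Cl'}$. So some root has absolute value at least $|\pi|^C$, which gives the required point.

For $h\in\cP$, let $h_0\in W[[s]]$ be a lift of $z(h)$ with the same $s$-adic order (take $h_0=0$ if $z(h)=0$). The second relation in \eqref{e:epsilon} gives
\[
|h-h_0(\pi)|\le|\pi|^{(m_1-C)/l}<|\pi|^{8\mu}\quad\text{on }Y_1 .
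\]
Apply this to $a$, $a_{ji}$ and $b_j$.
\end{proof}

\subsubsection{The ring $B$ and the point $y$}
Let $\cA:=\cO(Y_1)$. It is a finite projective $\cT$-module. Let $y:\cA\to L$ be a point with $u=0$, where $L$ is a finite extension of $K(\pi)$.

Let $\cA_0\subset\cA$ be the subring generated by the image of $\cP$ and by
\[
u_i/\pi,\qquad (a/\pi^\mu)^{\pm1},\qquad a_{ji}/a,\qquad b_j/a^8 .
\]
These finitely many elements have supremum norm at most $1$, so they are power-bounded. Hence $\cA_0$ is bounded. Since $\fm^l\subset(p,t,f_1,\dots,f_c)$, we have
\begin{equation}\label{e:small}
\fm^{lm_2}\cA_0\subset p\cA_0 .
\end{equation}

Let $B\subset\cA$ be generated by $\cA_0$ and all $\gamma_n(u_i)$. Dividing \eqref{e:relations} by $a$ shows that $B$ contains the divided powers of all $f_j$. So we get homomorphisms $D\to B\to\cO_L$. We denote their composition by $y$ as well.

Let $e$ be a large multiple of $4$ and $q:=p^e$. Put
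\[
\delta:=\gamma_{q-1}(f_1)\cdots\gamma_{q-1}(f_c)\in D .
\]
Let $B_q$ be the image of $B$ in $\cA/(u_1^q,\dots,u_c^q)$. It is torsion-free, and $u_i\delta=0$ in it.

\begin{lem}\label{l:coefficient}
There is a constant $c_1$, independent of $q$ and $N$, such that for $h\in B$,
\[
h\delta\in p^NB_q\quad\Longrightarrow\quad y(h)\in p^{N-c_1}\cO_L .
\]
\end{lem}

\begin{proof}
By projectivity there is a $\cT$-linear map $\lambda:\cA\to\cT\otimes_{K(\pi)}L$ with $\lambda(h)|_{u=0}=y(h)$. The set $\lambda(\cA_0)$ is bounded. So the coefficient of $u^\nu$ in its elements is bounded by a constant times $|\pi|^{-m_1|\nu|}$.

We have $m_2\ge pm_1$ and $v_p(\nu!)\ge|\nu|/p-c$. Hence the coefficients of elements of $\lambda(\cA_0)$ with respect to the $\gamma_\nu(u)$ lie in $p^{-c_1}\cO_L$, for some $c_1$. By linearity the same holds for $\lambda(B)$.

Now take the coefficient of $\prod_i\gamma_{q-1}(u_i)$. It vanishes on $\lambda(u_i^q\cA)$, and on $\lambda(h\delta)$ it equals $y(h)$.
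\end{proof}

\subsubsection{The torsion element}
Write $g:=f_{c+1}$, $a_i:=a_{c+1,i}$ and $b:=b_{c+1}$, so that $ag-pb=\sum_{i\le c}a_if_i$. Put $w:=em_2/(4\mu)$. For large $e$ we have $C_0e\le w\le q$. In $\cA_0$,
\begin{equation}\label{e:sizes}
a^w\in p^{e/4}\cA_0^\times,\qquad b^w\in q^2\cA_0 .
\end{equation}

Let $\delta_i\in D$ be obtained from $\delta$ by replacing $\gamma_{q-1}(f_i)$ with $\gamma_q(f_i)$. Then $f_i\delta=q\delta_i$. By \eqref{e:nilpotent}, we can write $b^w=qb'+\sum_{i\le c}b_i'f_i$ in $P$. So
\[
(ag-pb)\delta=q\sum a_i\delta_i,\qquad b^w\delta=q\xi,\quad\text{where }\xi:=b'\delta+\sum b_i'\delta_i .
\]

Define elements of $D$ by\footnote{They are truncations of the expansions of $a^{w-1}\gamma_{q-1}(g-pb/a)$ and $a^w\gamma_q(g-pb/a)$.}
\[
\Theta:=\sum_{j=0}^{w-1}a^{w-1-j}\gamma_j(-pb)\gamma_{q-1-j}(g),\qquad
\Psi:=\sum_{j=0}^{w-1}a^{w-j}\gamma_j(-pb)\gamma_{q-j}(g).
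\]
The identity $h\gamma_n(h)=(n+1)\gamma_{n+1}(h)$ gives
\[
(ag-pb)\Theta=q\Psi+w\gamma_w(-p)\,b^w\gamma_{q-w}(g).
\]
Multiplying by $\delta$, we find that $q\tau=0$, where
\[
\tau:=\delta\Psi+w\gamma_w(-p)\,\xi\,\gamma_{q-w}(g)-\Theta\sum a_i\delta_i .
\]

\subsubsection{End of the proof}
Apply Lemma~\ref{l:detect} to $B_q$. Keep only the variable $v:=v_{c+1}$, and send the positive divided powers of the other variables to zero. We get a homomorphism
\[
\Phi:D\to B_q\langle v\rangle/\mathfrak i .
\]
The coefficients of $\gamma_q(v)$ in elements of $\mathfrak i$ form the ideal
\[
qB_q+\sum_{n=1}^q\binom qn\fm^nB_q .
\]
We have $v_p\binom qn=e-v_p(n)$. So by \eqref{e:small}, this ideal lies in $p^{e-c_2}B_q$, where
\[
c_2:=\max_{n\ge1}\big(v_p(n)-\lfloor n/(lm_2)\rfloor\big)
\]
does not depend on $e$.

We claim that
\begin{equation}\label{e:image of tau}
\Phi(\tau)\equiv a^w\delta\,\gamma_q(v)\pmod q .
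\end{equation}
Indeed, the $\delta_i$ map to zero. The element $\xi$ maps to $b^w\delta/q$, which lies in $qB_q$ by \eqref{e:sizes}. It remains to compute the image of $\delta\Psi$. Put $\beta:=pb/a\in p\cA_0$. Then $g-\beta\in(u)\cA$, so $(g-\beta)\delta=0$ in $B_q$. Therefore $\delta\Psi$ maps to
\[
a^w\delta\sum_{j=0}^{w-1}\gamma_j(-\beta)\gamma_{q-j}(\beta+v).
\]
The sum extended to $j=q$ equals $\gamma_q(v)$. For $j\ge w$ we have $a^w\gamma_j(-\beta)\in b^w\cA_0\subset q^2\cA_0$. This proves \eqref{e:image of tau}.

Now suppose that $\theta\tau\in qD$. Taking the coefficient of $\gamma_q(v)$ in $\Phi(\theta\tau)$ gives $\theta a^w\delta\in p^{e-c_2}B_q$. By Lemma~\ref{l:coefficient} and \eqref{e:sizes},
\[
y(\theta)\in p^{3e/4-c_1-c_2}\cO_L .
\]
The homomorphism $y$ does not depend on $e$. So for $e$ large in terms of $m$, \eqref{e:torsion} holds with $\fb=(\tau)$ and $N=e$. \qed

\section{Varieties that are not lci}\label{s:converse}

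Suppose that $X$ is not lci. We will show that conditions (iii), (iv) and (v) of Theorem~\ref{t:main} fail. Then (ii) fails too, and the theorem is proved.

\subsection{A finitely presented crystal}
Fix a non-lci chart of our cover, with envelope $D$. Let $y$ be as in Theorem~\ref{t:torsion}. For $j\ge1$, let $\fb_j$ and $N_j$ be given by that theorem for $m=2j$.

By Lemma~\ref{l:flat}, the kernel of $p^n$ on $D^\bullet$ is a crystal, and it maps to $\cO$. For large $n$ it contains $\fb_j$. By Lemma~\ref{l:union}, it has a finitely generated subcrystal $G_j$ containing $\fb_j$.

Let $Q$ be the quotient of $\cO$ by the closure of the sum of the images of the $p^jG_j$. Modulo $p^N$ only the terms with $j<N$ contribute, so $Q$ is finitely presented.

On our chart, write $Q=\hD/\fa$. The ideal $\fa$ is topologically generated by torsion elements and contains the image of each $p^j\fb_j$. Applying \eqref{e:torsion} to $p^j\theta$ gives, for $\theta\in\hD$,
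\begin{equation}\label{e:annihilator}
\theta\fa\subset p^{N_j}\hD\quad\Longrightarrow\quad y(\theta)\in p^j\cO_L .
\end{equation}

\subsection{Failure of (iv) and (v)}
Since $y(\fa)=0$, base change along $y$ takes $Q$ to the one-dimensional space $L$. Suppose that $Q$ has a dual. Then the evaluation map $Q^\vee\otimes Q\to\cO$ is nonzero at $y$. Clearing denominators and evaluating on a suitable element of $Q^\vee$, we get a linear map $\hD/\fa\to\hD$ that is nonzero at $y$. The image $\theta$ of $1$ satisfies $\theta\fa=0$ and $y(\theta)\ne0$. This contradicts \eqref{e:annihilator}, so $Q$ is not dualizable.

In particular, $\cO\to Q$ is not an isomorphism up to isogeny. But $\omega_x$ takes it to an isomorphism, because torsion elements map to zero in $W(k(x))$. \qed

\subsection{Failure of (iii)}
Suppose that $\mathcal I$ is abelian. Then the epimorphism $\cO\to Q$ is the cokernel of a morphism $E\to\cO$ in $\mathcal I$. After multiplication by a power of $p$, this is a map of crystals whose composition with $\cO\to Q$ is zero. Its cokernel is isogenous to $Q$. So on our chart there are an integer $c$ and an ideal $I$, generated by $n$ elements for some $n$, such that
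\[
p^c\fa\subset\overline I\subset\fa .
\]
Here the bar denotes closure.

Let $I_N$ be the image of $I$ in $\hD/p^N\hD$, and put
\[
V_N:=I_N\otimes_{\hD,\,y}\cO_L,\qquad V:=\varprojlim V_N .
\]
The $V_N$ are compatible finite length quotients of $\cO_L^n$. Since $\cO_L^n$ is linearly compact, it surjects onto $V$. So the torsion of $V$ is killed by some $p^{c'}$.

Each torsion element of $\overline I$ defines a compatible system of elements of the $I_N$, hence a torsion element of $V$. Modulo $p^N$, the ideal $p^c\fa$ is generated by such elements, and it contains $p^cI$. So $p^cV_N$ lies in the image of the torsion of $V$. It follows that
\[
p^{c+c'}V_N=0\quad\text{for all }N .
\]

Therefore $\Fitt_0(V_N)$ contains $p^{n(c+c')}$. Fitting ideals commute with base change, so there is $\theta_N\in\Fitt_0(I_N)\subset\hD$ such that $y(\theta_N)$ divides $p^{n(c+c')}$. This element kills $I_N$. Hence $p^c\theta_N\fa\subset p^N\hD$.

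Taking $N=N_j$ and using \eqref{e:annihilator}, we get $j\le c+n(c+c')$ for every $j$. This is a contradiction. \qed

\begin{thebibliography}{BO83}

\bibitem[Be]{Be} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Mathematical Surveys and Monographs {\bf 33}, Amer. Math. Soc., 1990.

\bibitem[B]{B} P.~Berthelot, \emph{Cohomologie rigide et cohomologie rigide \`a supports propres, premi\`ere partie}, Pr\'epublication IRMAR 96-03, 1996.

\bibitem[BO78]{BO78} P.~Berthelot and A.~Ogus, \emph{Notes on crystalline cohomology}, Princeton University Press, 1978.

\bibitem[BO83]{BO83} P.~Berthelot and A.~Ogus, \emph{$F$-isocrystals and de Rham cohomology. I}, Invent. Math. {\bf 72} (1983), 159--199.

\bibitem[Bh]{Bh} B.~Bhatt, \emph{Torsion in the crystalline cohomology of singular varieties}, Doc. Math. {\bf 19} (2014), 673--687.

\bibitem[DTZ]{DTZ} V.~Di Proietto, F.~Tonini, and L.~Zhang, \emph{A crystalline incarnation of Berthelot's conjecture and K\"unneth formula for isocrystals}, J. Algebraic Geom. {\bf 32} (2023).

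\bibitem[Dr]{Dr} V.~Drinfeld, \emph{A stacky approach to crystals}, in: Dialogues between physics and mathematics, 19--47, Springer, 2022.

\bibitem[ES]{ES} H.~Esnault and A.~Shiho, \emph{Convergent isocrystals on simply connected varieties}, Ann. Inst. Fourier {\bf 68} (2018), 2109--2148.

\bibitem[H]{H} S.~Hattori, \emph{Ramification theory and perfectoid spaces}, Compos. Math. {\bf 150} (2014), 798--834.

\bibitem[LZ]{LZ} A.~Langer and L.~Zhang, \emph{Isocrystals on unibranch varieties and open immersions}, arXiv:2608.26393.

\bibitem[O]{O} A.~Ogus, \emph{$F$-isocrystals and de Rham cohomology. II. Convergent isocrystals}, Duke Math. J. {\bf 51} (1984), 765--850.

\bibitem[Sch]{Sch} P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. IHES {\bf 116} (2012), 245--313.

\bibitem[St]{St} The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.

\end{thebibliography}

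\end{document}
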